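# On C-test polynomials and the Whitehead problem for free algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $R_n$ be the polynomial algebra, the free associative algebra or the free Lie algebra of rank $n$ over an arbitrary field. We prove that, for large $n$, no algorithm decides whether two elements of $R_n$ are related by an automorphism, and no algorithm decides whether two one-relator quotients of $R_n$ are isomorphic. In the commutative case our quotients are coordinate rings of smooth irreducible affine hypersurfaces. Hence the isomorphism problems for algebraic varieties and for finitely generated commutative rings are undecidable. The proofs compress a tuple into one element, as the $C$-test words of Ivanov and Lee do in free groups. For free associative algebras we construct an exact analogue of these words.

## 1. Introduction

Let $K$ be a field, and let $R_n$ be the polynomial algebra, the free associative algebra or the free Lie algebra of rank $n$ over $K$. This paper gives a negative solution to both parts of the following problem.

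**Problem.** Is there an algorithm which, given $p,q\in R_n$, decides

(a) whether some automorphism of $R_n$ takes $p$ to $q$;

(b) whether the one-relator algebras $R_n/(p)$ and $R_n/(q)$ are isomorphic?

For free groups, (a) was solved by Whitehead [19]. Transferring such results from free groups to algebras is the program of Mikhalev, Shpilrain and Yu [13]. For $n=2$ and computable algebraically closed fields, (a) has a positive answer for polynomials [20, 11] and for free associative algebras [2]. In the commutative case, (b) is part of the isomorphism problem for algebraic varieties. Poonen [15] lists that problem as open, together with the isomorphism problem for finitely generated commutative rings.

Undecidability is known for several neighboring questions: endomorphic reducibility in free rings [17], equations in free algebras [7, 8], embeddings of varieties [6], and automorphisms moving a point into a subvariety [14]. We know of no earlier negative answer to (a) or (b) in any of the three cases.

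Our starting point is the work of Ivanov [4] and Lee [9] on a problem of Shpilrain. Lee constructed words whose value on a tuple generating a non-cyclic subgroup of a free group determines that tuple up to conjugation. A question about the automorphic orbit of a tuple thereby becomes a question about one element. The corresponding notion for algebras needs no conjugator (for a commutative relative, see [5]).

**Definition.** A polynomial $v(y_1,\dots,y_k)$ in non-commuting variables is a *$C$-test polynomial* if, for all $k$-tuples $X,Y$ in a free associative algebra and all $\lambda\in K$, the relation $v(X)=\lambda v(Y)\ne0$ implies $X=Y$.

Fix a group $G=\langle a_1,a_2\mid r_1,\dots,r_m\rangle$ with unsolvable word problem [10, Chapter IV]. We write words in the letters $a_1,\dots,a_4$, where $a_3,a_4$ stand for $a_1^{-1},a_2^{-1}$. The empty word is denoted by $\varnothing$.

**Theorem.** *Let $K$ be any field and let $n$ be sufficiently large. In each of the three cases one can compute from a word $w$ an element $p_w\in R_n$, with coefficients in the prime field of $K$, such that the following are equivalent:*

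(i) *$w=1$ in $G$;*

(ii) *some automorphism of $R_n$ takes $p_w$ to $p_\varnothing$;*

(iii) *$R_n/(p_w)\cong R_n/(p_\varnothing)$.*

*In the commutative case $p_w=yz_w-1$, where $y$ is one of the variables and $z_w$ is a non-zero polynomial in the others.*

In the associative and Lie cases we compress an undecidable linear system by means of the following polynomials. For $k\ge2$ choose $N\in\{k+2,k+3\}$ which is non-zero in $K$, and put
$$c=\prod_{i<j}\bigl(1+[y_i,y_j]\bigr)-1,\qquad u=c\prod_{i=1}^k(1+cy_i),$$
$$v_k(y_1,\dots,y_k)=u^N+u^{N-1}+\sum_{i=1}^k u^iy_i. \tag{1.1}$$

Linear systems over a polynomial algebra are decidable, so the commutative case needs another idea. We glue two copies of a variety along several disjoint hypersurfaces, using non-commuting automorphisms. An isomorphism between two such gluings amounts to solving a linear equation in which the unknowns are composed with these automorphisms, and this equation encodes the word problem. The glued varieties are total spaces of principal bundles for the additive group. The use of the class of such a bundle to distinguish total spaces goes back to the study of Danielewski's surfaces; see [3] for bundles over the punctured plane.

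Section 2 contains the compression lemmas and two linear forms of the word problem. Sections 3–5 treat the three cases of the Theorem. Since (ii) trivially implies (iii), we only need (i)⇒(ii) and (iii)⇒(i). The following corollaries are deduced in Section 6.

**Corollary 1.** *For large $n$, both parts of the Problem have a negative answer in all three cases, even with $q$ fixed.*

**Corollary 2.** *Over any field, no algorithm decides whether two smooth irreducible affine hypersurfaces, given by equations over the prime field, are isomorphic. No algorithm decides whether two finitely presented commutative rings are isomorphic.*

We also settle Shpilrain's problem for free associative algebras, where one value suffices.

**Corollary 3.** *If $n\ge2$, an endomorphism of $K\langle x_1,\dots,x_n\rangle$ with non-commutative image is determined by its value on $v_n(x_1,\dots,x_n)$.*

We have not tried to make $n$ small, and our results say nothing about projective varieties.

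## 2. Preliminary Lemmas

All algebras and homomorphisms are over $K$. Associative and commutative algebras have a unit. For a non-zero element $F$ of a free associative or Lie algebra, $\deg F$ and $\nu(F)$ denote the highest and the lowest degree of a non-zero homogeneous component of $F$.

**Lemma 1.** *The polynomial $v_k$ is a $C$-test polynomial. Moreover, $v_k(X)$ always has zero constant term, and $v_k(X)=0$ if and only if the entries of $X$ commute pairwise.*

*Proof.* If the entries commute, then $c(X)=u(X)=v_k(X)=0$. Suppose they do not. Every factor $1+[X_i,X_j]$ has constant term $1$, and one of them is not a constant. So $c(X)$ is non-zero and has zero constant term. Hence $F=u(X)$ is non-zero, has zero constant term, and has degree $e>\deg X_i$ for all $i$. Therefore
$$\deg\sum_{i=1}^kF^iX_i<(k+1)e\le(N-1)e, \tag{2.1}$$
and $v_k(X)$ has degree $Ne$. This proves the second sentence.

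Now let $v_k(X)=\lambda v_k(Y)\neq0$, and put $F'=u(Y)$. Order the monomials by degree and then lexicographically. The leading terms of $F^N$ and $\lambda F'^N$ agree. So $F$ and $F'$ have the same leading monomial $\ell$, and there is $\zeta\in K$ with $\zeta^N=\lambda$ such that $F$ and $\zeta F'$ have the same leading term. By (2.1),
$$\deg\bigl(F^N-(\zeta F')^N+F^{N-1}-\lambda F'^{N-1}\bigr)<(N-1)e. \tag{2.2}$$

Suppose that $\delta=F-\zeta F'\ne0$. Its leading monomial $\mu$ has positive degree. We have
$$F^N-(\zeta F')^N=\sum_{i=0}^{N-1}F^i\,\delta\,(\zeta F')^{N-1-i}.$$
The summands have the same leading coefficient, and their leading monomials are $\ell^i\mu\ell^{N-1-i}$. These monomials are all equal if $\ell\mu=\mu\ell$, and are strictly monotone in $i$ otherwise. As $N\ne0$ in $K$, the sum has degree $(N-1)e+\deg\mu$, contrary to (2.2).

Thus $F=\zeta F'$. Now (2.2) gives $\zeta^{N-1}=\lambda=\zeta^N$, so $\zeta=\lambda=1$. Finally, $\sum_iF^i(X_i-Y_i)=0$, and the non-zero summands would have distinct degrees. Hence $X=Y$. ∎

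In the commutative case, compression takes two steps. A *marked algebra* is a reduced commutative algebra $A$ with a tuple $(t_1,\dots,t_r)$ of its elements. Isomorphisms of marked algebras must respect the tuples. Put $t_{r+1}=0$ and $t_{r+2}=1$, and consider the binary form
$$\Phi=\varepsilon_2\prod_{i=1}^{r+2}(\varepsilon_1-t_i\varepsilon_2)^{2^i},$$
of degree $d=2^{r+3}-1$. Define
$$\widetilde A=A[\varepsilon_1,\varepsilon_2]\big/\bigl((\Phi)+(\varepsilon_1,\varepsilon_2)^{d+1}\bigr).$$

**Lemma 2.** *Two marked algebras $A,A'$ with the same $r$ are isomorphic if and only if $\widetilde A\cong\widetilde A'$.*

*Proof.* The "only if" part is clear. The nilradical of $\widetilde A$ is $\mathfrak n=(\varepsilon_1,\varepsilon_2)$, and $\widetilde A/\mathfrak n=A$. The $A$-module $\mathfrak n/\mathfrak n^2$ is free on $\varepsilon_1,\varepsilon_2$. The kernel of the multiplication map $\operatorname{Sym}^d_A(\mathfrak n/\mathfrak n^2)\to\mathfrak n^d$ is $A\Phi$.

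An isomorphism $\widetilde A\to\widetilde A'$ therefore induces an isomorphism $A\to A'$, by which we identify these algebras. It also induces an invertible linear substitution of $\varepsilon_1,\varepsilon_2$ over $A$ that carries $A\Phi$ to $A\Phi'$.

Let $\mathfrak p$ be a prime ideal of $A$, and work over the fraction field of $A/\mathfrak p$. The multiplicity of a linear factor of $\Phi$ is a sum of distinct powers of $2$. So it tells us which of the $r+3$ displayed factors are proportional to that factor. Hence the substitution carries each displayed factor of $\Phi$ to a multiple of the corresponding factor of $\Phi'$. In particular it preserves the lines spanned by $\varepsilon_1$, $\varepsilon_2$ and $\varepsilon_1-\varepsilon_2$, so it is scalar. It follows that $t_i\equiv t_i'\pmod{\mathfrak p}$. Since $A$ is reduced, $t_i=t_i'$. ∎

Next let $x,x'$ be two $b$-tuples of commuting variables, $b\geq1$, and let $q$ be an $l$-tuple in $K[x]$. Let $Q$ be the column consisting of the entries of $q$, the variables $x'$, and $l+b$ zeros. Let $s$ be a row and $t$ a column of new variables, both of the same length as $Q$. Put
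$$z(q)=(1+sQ)(1+st)\in S=K[x,x',s,t].$$

**Lemma 3.** *For $l$-tuples $q,q'$ the following are equivalent:*

(a) *$K[x]/(q)\cong K[x]/(q')$;*

(b) *some automorphism of $S$ takes $z(q)$ to $z(q')$;*

(c) *$S[z(q)^{-1}]\cong S[z(q')^{-1}]$.*

*Proof.* (a)⇒(b). We begin with the usual Tietze argument (compare [18]). Let an isomorphism $K[x]/(q(x))\to K[x']/(q'(x'))$ and its inverse be given by $x\mapsto\alpha(x')$ and $x'\mapsto\alpha'(x)$. In $K[x,x']$ we then have the equality of ideals
$$\bigl(q(x),\,x'-\alpha'(x)\bigr)=\bigl(q'(x'),\,x-\alpha(x')\bigr).$$
Apply first $x'\mapsto x'-\alpha'(x)$, then $x\mapsto x+\alpha(x')$, and then interchange $x$ and $x'$. The resulting automorphism $\beta$ carries the ideal $(q(x),x')$ onto $(q'(x),x')$.

Thus $\beta(Q)=(I,0)$ and $Q'=(I',0)$, where the tuples $I,I'$ generate the same ideal. Invertible row operations give
$$(I,0)\to(I,I')\to(0,I')\to(I',0).$$
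So $\beta(Q)=PQ'$ for an invertible matrix $P$ over $K[x,x']$. Extend $\beta$ to $S$ by $s\mapsto sP^{-1}$ and $t\mapsto Pt$. This automorphism takes $sQ$ to $sQ'$ and fixes $st$.

(b)⇒(c) is trivial.

(c)⇒(a). Put $H=S[z(q)^{-1}]$. Both factors of $z(q)$ are irreducible, since they have degree one in $s$ and reduce to $1$ at $s=0$. So every unit of $H$ is a scalar times a product of integer powers of $1+sQ$ and $1+st$.

Let $J$ be the ideal of $H$ generated by all $\partial(e)$, where $e$ is a unit and $\partial$ is a $K$-derivation of $H$. Then $J$ is generated by the partial derivatives of $sQ$ and $st$, that is, by the entries of $s$, $t$ and $Q$. Hence $H/J\cong K[x]/(q)$. The definition of $J$ is intrinsic, so (a) follows. ∎

**Remark.** The proof remains valid if we append to $Q$ a zero or a new variable, lengthening $s$ and $t$ accordingly. These operations raise the number of variables of $S$ by $2$ and $3$, respectively.

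We now give two linear forms of the word problem. The first is Mihailova's construction [12], read as an orbit problem as in [1].

Embed the free group on $a_1,a_2$ in $SL_2(\mathbb Z)$. Let $\Lambda$ be a non-zero commutative ring, and let $C$ be the group ring over $\Lambda$ of the additive group $M_2(\mathbb Z)$. Thus $C$ is a Laurent polynomial ring in four variables, with monomials $e^X$ for $X\in M_2(\mathbb Z)$. The additive automorphisms
$$X\mapsto a_iXa_i^{-1}\quad(i=1,2),\qquad X\mapsto r_jX\quad(j=1,\dots,m)$$
induce $\Lambda$-automorphisms $\sigma_1,\dots,\sigma_{m+2}$ of $C$. Put $h_w=e^w-e^{\mathrm{Id}}$.

**Lemma 4.** *We have $h_w\in\sum_j(\s_j-1)C$, where $\s_j=\sigma_j$, if and only if $w=1$ in $G$.*

*Proof.* Under the group generated by the displayed maps, the orbit of $\mathrm{Id}$ is the normal closure $\mathcal N$ of $r_1,\dots,r_m$. If $w\in\mathcal N$, a telescoping sum puts $h_w$ in $\sum_j(\sigma_j-1)C$. Conversely, the sum of the coefficients of the monomials $e^X$ with $X\in\mathcal N$ vanishes on $\sum_j(\sigma_j-1)C$. Its value on $h_w$ is $-1$ if $w\notin\mathcal N$. ∎

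Let $U_0=K\langle a_1,\dots,a_4\rangle$, and regard words as monomials of $U_0$. The kernel of $U_0\to K[G]$ is generated by the elements $r_j-1$ together with
$$a_1a_3-1,\quad a_3a_1-1,\quad a_2a_4-1,\quad a_4a_2-1.$$
Call these generators $\rho_1,\dots,\rho_{m+4}$.

**Lemma 5.** *We have $w-1\in\sum_i[a_i,U_0]+\sum_j\rho_jU_0$ if and only if $w=1$ in $G$.*

*Proof.* The identity $[xy,z]=[x,yz]+[y,zx]$ shows that $\sum_i[a_i,U_0]$ is the span of all commutators. Modulo this span, $x\rho_jy\equiv\rho_jyx$. So the subspace in question is the sum of the commutator span and the kernel of $U_0\to K[G]$. It therefore contains $w-1$ if $w=1$ in $G$. Conversely, the coefficient of the identity in $K[G]$ vanishes on this subspace, and its value on $w-1$ is $-1$ if $w\ne1$. ∎

## 3. The commutative case

Put $k=m+3$ and
$$\Lambda=K[\tau,\Delta^{-1}],\qquad \tau_j=\tau^j\quad(1\le j\le k),\qquad \Delta=\prod_{i<j}(\tau_j-\tau_i).$$
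Let $C$ and $\sigma_1,\dots,\sigma_{k-1}$ be as in Lemma 4. Define the domains
$$E=C[f,g],\qquad D=E[\xi,\eta]/(f\eta-g\xi-1).$$
For $\psi\in E$, let $T_\psi$ be the $E$-automorphism of $D$ given by
$$\xi\mapsto\xi+f\psi,\qquad \eta\mapsto\eta+g\psi.$$

**Lemma 6.** *Every $E$-automorphism $\alpha$ of $D$ equals $T_\psi$ for some $\psi\in E$.*

*Proof.* The localizations $D_f=E_f[\xi]$ and $D_g=E_g[\eta]$ are polynomial rings in one variable over domains. Hence
$$\alpha(\xi)=\lambda\xi+\mu,\qquad \alpha(\eta)=\lambda'\eta+\mu',$$
with $\lambda\in E_f^\times$, $\mu\in E_f$, $\lambda'\in E_g^\times$ and $\mu'\in E_g$. Substituting in $f\eta-g\xi=1$ gives $\lambda=\lambda'$ and
$$f\mu'-g\mu=1-\lambda.$$
Thus $\lambda\in E_f^\times\cap E_g^\times=C^\times$. Viewed as Laurent polynomials in $f,g$ over $C$, neither $f\mu'$ nor $g\mu$ has a constant term. So $\lambda=1$, and $\psi=\mu/f=\mu'/g$ lies in $E_f\cap E_g=E$. ∎

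Put $\Pi=\prod_{j=1}^k(g-\tau_jf)$. Any two factors of $\Pi$ generate the ideal $(f,g)=D$. Therefore
$$D/(\Pi)=D_1\times\dots\times D_k,\qquad D_j=D/(g-\tau_jf)=C[f^{\pm1},\xi].$$
A bar will denote reduction modulo $\Pi$.

For $h\in C$ define an automorphism $\gamma_h$ of $D/(\Pi)$ factor by factor.

- On $D_j$ with $j<k$, it fixes $f$ and $\xi$ and acts on $C$ as $\sigma_j$.
- On $D_k$, it fixes $C$ and $f$ and sends $\xi$ to $\xi+hf^{k-1}$.

Now set
$$A_h=\{(F,F')\in D\times D:\ \overline F=\gamma_h(\overline{F'})\}. \tag{3.1}$$
Geometrically, two copies of $SL_2\times\operatorname{Spec}C$ have been glued along $k$ disjoint hypersurfaces.

The algebra $A_h$ is reduced, and both projections $A_h\to D$ are onto. We mark $A_h$ by the sixteen elements $(\Pi\omega,0)$ and $(0,\Pi\omega)$, where $\omega$ runs through $1,f,g,\tau$ and the four Laurent variables of $C$.

**Lemma 7.** *The marked algebras $A_0$ and $A_h$ are isomorphic if and only if $h\in\sum_{j<k}(\sigma_j-1)C$.*

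*Proof.* The kernels of the two projections are the annihilators of $(\Pi,0)$ and $(0,\Pi)$. So a marked isomorphism $A_0\to A_h$ is the restriction of a pair $(\alpha,\alpha')$ of automorphisms of the two copies of $D$. Both automorphisms fix every $\Pi\omega$, hence every $\omega$, hence all of $E$. By Lemma 6, $\alpha=T_\psi$ and $\alpha'=T_{\psi'}$ for some $\psi,\psi'\in E$.

Conversely, every pair $(T_\psi,T_{\psi'})$ fixes the marked elements. It carries $A_0$ onto $A_h$ exactly when
$$\overline{T}_\psi\,\gamma_0=\gamma_h\,\overline{T}_{\psi'}.$$
On each $D_j$ the two sides agree on $C$ and on $f$. Evaluating them on $\xi$, we find that the condition is
$$\begin{aligned}
\psi(f,\tau_jf)&=\sigma_j\bigl(\psi'(f,\tau_jf)\bigr)\qquad(j<k),\\
\psi(f,\tau_kf)&=\psi'(f,\tau_kf)+hf^{k-2}.
\end{aligned} \tag{3.2}$$

If (3.2) has a solution, we may discard all homogeneous parts of $\psi,\psi'$ whose degree in $f,g$ is not $k-2$. By Lagrange interpolation, a vector $(b_j)\in C^k$ has the form $(\psi(1,\tau_j))$ with $\psi$ homogeneous of degree $k-2$ if and only if
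$$\sum_{j=1}^k\lambda_jb_j=0,\qquad\text{where }\lambda_j=\prod_{i\ne j}(\tau_j-\tau_i)^{-1}.$$
So (3.2) is solvable exactly when there are $b'_1,\dots,b'_k\in C$ with
$$\sum_{j=1}^k\lambda_jb'_j=0,\qquad \sum_{j<k}\lambda_j\sigma_j(b'_j)+\lambda_k(b'_k+h)=0.$$
The first equation merely determines $b'_k$. Eliminating $b'_k$ leaves
$$\sum_{j<k}\lambda_j(\sigma_j-1)b'_j=-\lambda_kh.$$
The $\lambda_j$ are units fixed by all the $\sigma_i$, so the lemma follows. ∎

**Lemma 8.** *Let $h$ have coefficients in the prime field. Then one can compute a finite presentation of $A_h$ over the prime field, together with polynomials representing the marked elements. The numbers of generators and relations do not depend on $h$.*

*Proof.* Fix a finite presentation $D=K[\mathbf y]/(\mathcal R(\mathbf y))$ over the prime field. Choose tuples of polynomials $\Gamma,\Gamma'$ representing $\gamma_h(\overline{\mathbf y})$ and $\gamma_h^{-1}(\overline{\mathbf y})$. Define $\pi:K[Y,Y',\epsilon]\to A_h$ by
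$$Y\mapsto(\mathbf y,\Gamma'(\mathbf y)),\qquad Y'\mapsto(\Gamma(\mathbf y),\mathbf y),\qquad \epsilon\mapsto(\Pi,0).$$
Its components $\pi_1,\pi_2$ map onto $D$, with kernels
$$I_1=\bigl(\mathcal R(Y),\,Y'-\Gamma(Y),\,\epsilon-\Pi(Y)\bigr),\qquad I_2=\bigl(\mathcal R(Y'),\,Y-\Gamma'(Y'),\,\epsilon\bigr).$$
The image of $\pi$ contains $\Pi D\times0$, which is the kernel of the second projection. Hence $\pi$ is onto.

For each listed generator $q$ of $I_2$ we have $\pi_1(q)\in\Pi D$. So we can choose $q^*$ with $q-\epsilon q^*\in I_1$. Modulo the elements $q-\epsilon q^*$, any element of $I_2$ has the form $\epsilon F$. If that element also lies in $I_1$, then $\Pi\,\pi_1(F)=0$, and so $F\in I_1$. Thus $\ker\pi=I_1\cap I_2$ is generated by the elements $q-\epsilon q^*$ and the products of $\epsilon$ with the listed generators of $I_1$.

All the required polynomials, including those for the marked elements, exist over the prime field. They can be found by enumeration, since equality in $D$ and in $D/(\Pi)$ is decidable. ∎

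*Proof of the Theorem (commutative case).* By Lemma 8 we can compute a presentation
$$\widetilde A_{h_w}=K[x]/(q_w),$$
where the lengths of $x$ and $q_w$ do not depend on $w$. Put
$$p_w=y\,z(q_w)-1\in S[y].$$
By the Remark after Lemma 3, we may arrange that $S[y]=R_n$ for any sufficiently large $n$. Note that $h_\varnothing=0$ and $R_n/(p_w)=S[z(q_w)^{-1}]$.

By Lemmas 4 and 7, we have $w=1$ in $G$ if and only if the marked algebras $A_{h_w}$ and $A_0$ are isomorphic. By Lemma 2, this happens if and only if $K[x]/(q_w)\cong K[x]/(q_\varnothing)$. Lemma 3 now gives both (i)⇒(ii) and (iii)⇒(i). ∎

## 4. The associative case

Let $U=K\langle a_1,\dots,a_4,x_1,\dots,x_l\rangle$ with $l\ge m+8$. Let $R_n$, where $n=l+5$, be obtained from $U$ by adjoining one more free generator $s$. Put
$$\ell=\sum_{i=1}^4[a_i,x_i]+\sum_{j=1}^{m+4}\rho_jx_{4+j},$$
$$z_w=v_5(a_1,\dots,a_4,\ \ell+1-w),\qquad p_w=s\,z_w\,s.$$
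By Lemma 1, $z_w\ne0$.

**Lemma 9.** *If $R_n/(p_w)\cong R_n/(p_{w'})$, then $\phi(z_w)\in Kz_{w'}$ for some automorphism $\phi$ of $U$.*

*Proof.* Call the two algebras $B,B'$, and let $\theta:B\to B'$ be an isomorphism. Both are graded by the degree in $s$. Let $I,I'$ be their ideals generated by $s$, so that $B/I=B'/I'=U$.

Let $\pi:B\to U$ be $\theta$ followed by reduction modulo $I'$. Since $U$ is a domain, either $\pi(s)=0$ or $\pi(z_w)=0$. In the second case $\pi(a_1),\dots,\pi(a_4)$ commute by Lemma 1, so their linear parts are proportional. The linear parts of the images of all $l+5$ generators then span a space of dimension at most $l+2$. This is impossible, because $\pi$ is onto and $U$ has rank $l+4$.

Hence $\theta(I)\subseteq I'$, and by symmetry $\theta(I)=I'$. So $\theta$ induces an automorphism $\phi$ of $U$.

The bimodule $I'/I'^2$ is free of rank one over $U\otimes U^{\mathrm{op}}$, and it is generated by $\theta(s)$. The only one-sided invertible elements of the graded domain $U\otimes U^{\mathrm{op}}$ are the non-zero scalars. Therefore $\theta(s)\equiv\mu s\pmod{I'^2}$ with $\mu\in K^\times$.

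The component of $s$-degree two of the relation $\theta(sz_ws)=0$ now reads $s\,\phi(z_w)\,s=0$. That component of $B'$ is $U\otimes(U/Kz_{w'})\otimes U$. Hence $\phi(z_w)\in Kz_{w'}$. ∎

*Proof of the Theorem (associative case).* Suppose that $w=1$ in $G$. By Lemma 5, the linear equation $\ell=w-1$ has a solution $x_i=X_i\in U_0$. The automorphism $x_i\mapsto x_i+X_i$, fixing the other generators, takes $\ell+1-w$ to $\ell$. So it takes $p_w$ to $p_\varnothing$.

Conversely, assume (iii). Lemma 9 gives $\phi(z_w)=\lambda z_\varnothing\ne0$. By Lemma 1, $\phi(a_i)=a_i$ for all $i$ and $\phi(\ell)+1-w=\ell$. Apply the retraction $U\to U_0$ that kills every $x_i$. It sends the elements $\phi(x_i)$ to a solution of $\ell=w-1$ in $U_0$. By Lemma 5, $w=1$ in $G$. ∎

## 5. The Lie case

The enveloping algebra of a free Lie algebra is the free associative algebra on the same generators. We write $z\cdot x$ for its adjoint action. We use two standard facts (see [16]).

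- Commuting elements of a free Lie algebra are linearly dependent.
- In the free Lie algebra on $Z\sqcup Z'$, the ideal generated by $Z'$ is the free Lie algebra on the vector space $K\langle Z\rangle\cdot Z'$, and this space is a free $K\langle Z\rangle$-module on $Z'$ (Lazard elimination).

Let $L_1$ be the free Lie algebra on $a_1,\dots,a_4,b_1,b_2$. Consider the following linear expressions in unknowns $X_i,Y_i,Z_{ij},V_j$:
$$\begin{aligned}
\ell_i&=[b_1,X_i]-[Y_i,b_2]+\sum_{j=1}^4[a_j,Z_{ij}]\qquad(1\le i\le4),\\
\ell_0&=\sum_{i=1}^4\bigl([b_1,a_i\cdot X_i]+[a_i\cdot Y_i,b_2]\bigr)+\sum_{j=1}^{m+4}[b_1,\rho_j\cdot V_j]+\sum_{j=1}^4[a_j,Z_{0j}].
\end{aligned}$$
Equations of a similar shape are used in [8]. Put $c_w=[b_1,(w-1)\cdot b_2]$.

**Lemma 10.** *The system $\ell_1=\dots=\ell_4=0$, $\ell_0=c_w$ has a solution in $L_1$ if and only if $w=1$ in $G$.*

*Proof.* Grade $L_1$ by the degrees in $b_1$ and $b_2$. By Lazard elimination, $p\otimes q\mapsto[p\cdot b_1,q\cdot b_2]$ identifies $U_0\otimes U_0$ with the component $W$ of bidegree $(1,1)$.

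Let $*$ be the anti-automorphism of $U_0$ with $a_i^*=-a_i$. Define $\beta:W\to U_0$ by
$$\beta([p\cdot b_1,q\cdot b_2])=p^*q.$$
This map kills $\sum_j[a_j,W]$. Modulo that subspace, $[p\cdot b_1,q\cdot b_2]\equiv[b_1,(p^*q)\cdot b_2]$. Hence $\ker\beta=\sum_j[a_j,W]$.

Taking components of bidegree $(1,1)$ in the equations, we see that the system is solvable if and only if it has a solution of the form
$$X_i=q_i\cdot b_2,\qquad Y_i=p_i\cdot b_1,\qquad V_j=t_j\cdot b_2,\qquad Z_{ij}\in W,$$
with $p_i,q_i,t_j\in U_0$. Suitable $Z_{ij}$ exist exactly when the equations hold after applying $\beta$. This means that $q_i=p_i^*$ and
$$\sum_i(a_iq_i-q_ia_i)+\sum_j\rho_jt_j=w-1.$$
Now apply Lemma 5. ∎

For the next lemma, let $L_0$ be any free Lie algebra of finite rank, with enveloping algebra $U$. Let $L$ be obtained from $L_0$ by adjoining a free generator $s$.

**Lemma 11.** *Let $z,z'\in U$ be non-zero with zero constant terms, and let $M\ge\max(\nu(z),\nu(z'))+2$. Put*
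$$p=(\operatorname{ad}s)^M(z\cdot s),\qquad p'=(\operatorname{ad}s)^M(z'\cdot s).$$
*If $L/(p)\cong L/(p')$, then $\phi(z)\in Kz'$ for some automorphism $\phi$ of $L_0$.*

*Proof.* Lift an isomorphism $\theta$ to an endomorphism $\Theta$ of $L$. Since $p,p'\in[L,L]$, the map $\Theta$ is invertible on $L/[L,L]$, and therefore preserves $\nu$. Grade $L$ by the degree in $s$. As $\Theta(p)\in(p')$, every non-zero component of $\Theta(p)$ has $s$-degree at least $M+1$.

**Claim.** *The component $s_0\in L_0$ of $\Theta(s)$ is zero.*

*Proof of the Claim.* Suppose that $s_0\ne0$. The element $F=\Theta([s,z\cdot s])$ satisfies $\nu(F)=\nu(z)+2\le M$. So its non-zero component $F_0$ of lowest $s$-degree has $s$-degree at most $M$.

A non-zero bracket $[s_0,F']$ has larger $\nu$ than $s_0$, so it does not lie in $Ks_0$. Now $F_0$ either has positive $s$-degree or is such a bracket. Hence $F_0\notin Ks_0$, and by induction $(\operatorname{ad}s_0)^{M-1}F_0\ne0$. This is a component of $\Theta(p)$ of $s$-degree at most $M$, a contradiction. ∎

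By the Claim and symmetry, $\theta$ carries the ideal $I$ generated by $s$ onto the corresponding ideal $I'$. It therefore induces an automorphism $\phi$ of $L_0$. Both $I/[I,I]$ and $I'/[I',I']$ are free $U$-modules on $s$. So the component of $\Theta(s)$ of $s$-degree one is $\mu s$ for some $\mu\in K^\times$.

Extend $\phi$ to $L$ by fixing $s$. The component of $\Theta(p)$ of $s$-degree $M+1$ is $\mu^{M+1}\phi(p)$, and the corresponding component of the ideal $(p')$ is $U\cdot p'$. Thus $\phi(p)=t\cdot p'$ for some $t\in U$. The same argument for $\theta^{-1}$ gives $p'=t'\cdot\phi(p)$ for some $t'\in U$.

By Lazard elimination, the component of $L$ of $s$-degree $M+1$ embeds in the domain $U^{\otimes(M+1)}$. Here $U$ acts by left multiplication through the iterated coproduct, which is injective. So $(t't-1)\cdot p'=0$ implies $t't=1$, and $t$ is a scalar. Finally,
$$(\operatorname{ad}s)^M\bigl((\phi(z)-tz')\cdot s\bigr)=0$$
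forces $\phi(z)-tz'\in K$. Comparing constant terms gives $\phi(z)=tz'$. ∎

*Proof of the Theorem (Lie case).* Let $L_0$ be freely generated by $a_1,\dots,a_4,b_1,b_2$ and the unknowns of Lemma 10. Add unused unknowns so that $L$ has the required rank $n$. Put
$$z_w=v_{11}(a_1,\dots,a_4,\,b_1,b_2,\,\ell_1,\dots,\ell_4,\,\ell_0-c_w)\in U.$$
Killing $b_1,b_2$ and all the unknowns sends $z_w$ to the non-zero element $z^\circ=v_{11}(a_1,\dots,a_4,0,\dots,0)$. Hence $\nu(z_w)\le\nu(z^\circ)$ for every $w$. Set
$$M=\nu(z^\circ)+2,\qquad p_w=(\operatorname{ad}s)^M(z_w\cdot s).$$

If $w=1$ in $G$, take a solution given by Lemma 10 and add it to the unknowns. This automorphism takes $z_w$ to $z_\varnothing$, and so takes $p_w$ to $p_\varnothing$.

Conversely, assume (iii). Lemma 11 gives $\phi(z_w)=\lambda z_\varnothing\ne0$. By Lemma 1, $\phi$ fixes the $a_i$, the $b_i$ and $\ell_1,\dots,\ell_4$, and $\phi(\ell_0)-c_w=\ell_0$. Composing $\phi$ with the retraction $L_0\to L_1$ that kills the unknowns gives a solution of the system of Lemma 10. Hence $w=1$ in $G$.

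The Theorem is now proved in all three cases. ∎

## 6. Proofs of the Corollaries

*Proof of Corollary 1.* An algorithm for either part of the Problem, applied to $p_w$ and the fixed element $p_\varnothing$, would solve the word problem in $G$. ∎

*Proof of Corollary 2.* In the commutative case, the hypersurface $p_w=0$ is isomorphic to the non-empty open subset $z_w\ne0$ of affine $(n-1)$-space. It is therefore smooth and irreducible. By the Theorem, it is isomorphic to the fixed hypersurface $p_\varnothing=0$ if and only if $w=1$ in $G$.

For the second assertion take $K=\mathbb F_2$. The algebras $R_n/(p_w)$ are then finitely presented commutative rings, and every ring isomorphism between them is $K$-linear. ∎

*Proof of Corollary 3.* Let $\psi$ be an endomorphism with non-commutative image, and let $\phi$ be any endomorphism that agrees with $\psi$ on $v_n(x_1,\dots,x_n)$. By Lemma 1 the common value is non-zero, and therefore $\phi(x_i)=\psi(x_i)$ for all $i$. ∎
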